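\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\ve}{\mathbf e}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\res}{\mathsf R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\begin{document}
\title{A Gaussian free field with variable stiffness for $q$-weighted Robinson-Schensted algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $q$-weighted Robinson-Schensted algorithm of \cite{op13} turns a permutation into a random pair of standard tableaux. We prove that, for a uniform permutation and any fixed $q\in[0,1)$, the height fluctuations of the two tableaux converge jointly to a Gaussian free field on a strip, conditioned to have zero area on each cross-section. The stiffness of the field varies from point to point and is given by a linear integral equation. This extends Kerov's central limit theorem to an interacting model. The theorem holds for all fixed Macdonald parameters $q,t\in[0,1)$, so it also covers the insertion algorithms of Borodin-Petrov, Bufetov-Petrov and Aigner-Frieden.
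\end{abstract}

\section{Introduction}
O'Connell and Pei \cite{op13} deformed the Robinson-Schensted (RS) algorithm into a random algorithm with a parameter $q$. Pei \cite{pei14} described it on permutations by a growth graph, and deduced that inverting the input exchanges the two output tableaux in law. Here we determine the global fluctuations of these tableaux when the input is a large uniform permutation.

For the classical algorithm, the common shape of the tableaux has the limit found by Logan and Shepp \cite{ls77} and Vershik and Kerov \cite{vk77}. Kerov \cite{kerov93,io02} showed that its fluctuations are Gaussian, and Raposo \cite{raposo} identified the fluctuations of a whole tableau as a conditioned Gaussian free field (GFF). These results rest on the hook formula or on the characters of the symmetric group.

For the $q$-weighted algorithm the output is a Macdonald process \cite{bc14} with $t=0$. Every pair $(q,t)$ arises from the algorithm of Aigner and Frieden \cite{af22}. Our result is as follows. For $0\le a\le\pi$, let $Z(a)$ be the value at $y=a$ of the solution $\zeta$ of
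\begin{equation}\label{eq:K}
\zeta(y)+\int_{-a}^aK(y-y')\zeta(y')\,dy'=1,\qquad
K(y)=\frac1\pi\sum_{j\ge1}\frac{q^j-t^j}{1-q^j}\cos jy .
\end{equation}
Glue the two tableaux along the boundary of their common shape. Explicit coordinates $(a,s)$ turn the glued region into the strip $(0,\pi)\times\R$. In these coordinates the centred height function converges to the Gaussian field with formal density
\[
\exp\Big(-\frac\pi2\iint\frac{|\nabla H|^2}{Z(a)^2}\,da\,ds\Big)
\]
and zero boundary values, conditioned to leave the size of every subtableau unchanged. Exchanging the two tableaux is the reflection $s\mapsto-s$. The stiffness $\pi/Z^2$ is constant only when $q=t$. The precise statement is Theorem \ref{thm:main}.

Gaussian fluctuations of this kind were known for Jack measures \cite{df16,moll23} and for Macdonald processes in regimes where $q\to1$ \cite{bg15,bcf18,ahn20}. At fixed parameters the main tool, the Macdonald difference operators, computes moments of the quantities $q^{\lambda_i}t^{-i}$, which are dominated by one end of the diagram. Accordingly, the fluctuation results at fixed parameters closest to ours concern the edge \cite{borodin18,dimitrov18,ach24}. For general fixed $(q,t)$, a law of large numbers for rows and columns on the linear scale was obtained only recently, by Gorin \cite{gorin26}. We know of no earlier central limit theorem for the bulk of the diagram at fixed $q\ne t$.

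Equation \eqref{eq:K} has the form of the dressed charge equation of the Bethe ansatz \cite{kbi93}. Physicists predict that an interacting integrable model with a curved limit shape fluctuates as a GFF whose local coupling is the square of the dressed charge \cite{bd18,gbdj19}. Convergence to a GFF of constant stiffness has been proved in translation invariant states of weakly interacting dimers \cite{gmt17} and of the six-vertex model \cite{dklm26}. Our theorem gives a field of the predicted form with non-constant stiffness, at every strength of the interaction. The Bethe ansatz is not used.

The proof studies multiplication by the power sum $p_j$ in the Macdonald basis. We show that it adds $j$ boxes close to one another, with a weight which depends essentially on the nearby part of the diagram. This has two consequences. First, $p_j$ splits into two parts when the diagram is cut along a diagonal, and a sum rule forces the averages of the two parts to solve an obstacle problem. Second, the double commutators of a linear statistic with the power sums are small. So in the limit the statistic is a linear combination of creation and annihilation operators, and hence Gaussian.

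Some of these ideas have precedents. The Fock space view of such central limit theorems appears in Moll's work on Jack measures \cite{moll23}. The down-up operator, which gives us compactness, was used for the Plancherel measure by Fulman \cite{fulman05}. The locality of $p_j$ is a linked cluster argument, and the splitting is an approximate analogue of the factorisation of hook Schur functions \cite{br87}.

Section \ref{s:classical} fixes notation and recalls the classical case. Section \ref{s:qrs} describes the $q$-weighted algorithm and the law of its output. Section \ref{s:equation} studies \eqref{eq:K}, and Section \ref{s:main} states the theorem. The proof occupies Sections \ref{s:local}, \ref{s:shape} and \ref{s:gauss}. Other algorithms are discussed in Section \ref{s:other}.

\section{Classical Robinson-Schensted algorithm}\label{s:classical}
We identify a partition $\lambda$ with its diagram. The box in row $i$ and column $j$ has \emph{content} $j-i$. For $x\in\Z$, the \emph{height} $h_\lambda(x)$ is the number of boxes of content $x$, and the \emph{profile} is
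\[
\omega_\lambda(x)=|x|+2h_\lambda(x).
\]
The profile has steps $\pm1$, and we interpolate it linearly. For a standard tableau $P$, we write $P^m$ for the subtableau of entries at most $m$, and $\sh P^m$ for its shape.

Given $\sigma\in S_n$, put a cross in each cell $(i,\sigma(i))$ of an $n\times n$ grid, and label the vertices on the left and bottom sides by $\emptyset$. Suppose a cell has the label $\lambda$ at its southwest corner and $\mu^1,\mu^2$ at the two adjacent corners. Fomin's growth rule for column insertion gives the label $\nu$ of the fourth corner.
\begin{enumerate}
\item If the cell has a cross, then $\lambda=\mu^1=\mu^2$, and $\nu$ is $\lambda$ with a box added in a new row.
\item If $\mu^1=\mu^2$ is $\lambda$ with a box added in row $i$, then $\nu$ is $\mu^1$ with a box added in the last possible row among $1,\dots,i$.
\item Otherwise $\nu=\mu^1\cup\mu^2$.
\end{enumerate}
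The labels along the right and top sides are the shapes of the subtableaux of the output $P$ and $Q$.

\begin{thm}[\cite{ls77,vk77,kerov93,io02}]\label{thm:classical}
Let $\lambda$ be the shape of the output for a uniform $\sigma\in S_n$. As $n\to\infty$, uniformly in $u$ and in probability,
\[
n^{-1/2}\omega_\lambda(u\sqrt n)\to\frac1\pi\int_0^\pi|u-2\cos a|\,da .
\]
When integrated against polynomials, $h_\lambda-\E h_\lambda$ at the point $2\sqrt n\cos a$ converges in law to
$\frac1\pi\sum_{j\ge2}j^{-1/2}\xi_j\sin ja$, where the $\xi_j$ are independent standard Gaussians.
\end{thm}
We quote this for comparison only.

\section{The $q$-weighted algorithm with random permutation input}\label{s:qrs}
By \cite{pei14}, the $q$-weighted algorithm keeps rule 3 and makes the row $j$ of the new box random in the other two rules. Put $\lambda_0=\infty$. In rule 1, row $j$ has probability $q^{\lambda_j}-q^{\lambda_{j-1}}$. In rule 2, row $j<i$ has probability
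\[
\frac{1-q}{1-q^{\lambda_{i-1}-\lambda_i}}\big(q^{\lambda_j-\lambda_i-1}-q^{\lambda_{j-1}-\lambda_i-1}\big),
\]
and row $i$ has the remaining probability.

To describe the law of the output we recall some facts from \cite[Chapter VI]{mac}. Fix $q,t\in[0,1)$ and put
\[
c_j=\frac{1-q^j}{1-t^j},\qquad \theta_m=\sqrt{m/c_1}.
\]
Let $\Lambda=\R[p_1,p_2,\dots]=\bigoplus_m\Lambda^m$ be the ring of symmetric functions with the Macdonald inner product. Thus $\|1\|=1$, and the adjoint of multiplication by $p_j$ is $p_j^*=jc_j\,\partial/\partial p_j$. In particular
\begin{equation}\label{eq:degree}
\sum_{j\ge1}c_j^{-1}p_jp_j^*=m\quad\text{on }\Lambda^m .
\end{equation}
For a box $\square\in\lambda$ with arm length $a$ and leg length $l$, let
\[
b_\lambda(\square)=\frac{1-q^at^{l+1}}{1-q^{a+1}t^l},
\]
and let $b_\lambda(\square)=1$ for $\square\notin\lambda$. Put $b_\lambda=\prod_\square b_\lambda(\square)$. The normalised Macdonald functions $\ve_\lambda=b_\lambda^{1/2}P_\lambda$ form an orthonormal basis of $\Lambda$. A function of $\lambda$ will be regarded as an operator diagonal in this basis.

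The functions $g_j=b_{(j)}P_{(j)}$ generate $\Lambda$. The Pieri rule \cite[VI (6.24)]{mac} says that $\ip{\ve_\lambda}{g_j\ve_\mu}$ vanishes unless $\lambda/\mu$ is a horizontal strip of size $j$, and then
\begin{equation}\label{eq:pieri}
\ip{\ve_\lambda}{g_j\ve_\mu}=\prod_\square\Big(\frac{b_\lambda(\square)}{b_\mu(\square)}\Big)^{\pm1/2},
\end{equation}
with the sign $+$ exactly when the column of $\square$ meets $\lambda/\mu$. Note that $p_1=c_1g_1$ has non-negative entries.

For a standard tableau $P$ of size $n$, let $\wt P=\prod_{i=1}^n\ip{\ve_{\sh P^i}}{p_1\ve_{\sh P^{i-1}}}$. On pairs of standard tableaux of size $n$ with equal shapes, define
\begin{equation}\label{eq:law}
\mathbb P(P,Q)=\frac{\wt P\,\wt Q}{n!\,c_1^n}.
\end{equation}
In Macdonald's notation this is $c_1^n\psi_P\varphi_Q/n!$. For $t=0$ it is the law of the output of the $q$-weighted algorithm on a uniform permutation; see \cite[Section 6]{op13} and \cite{af22}. From now on $(P,Q)$ has the law \eqref{eq:law}, with $t$ arbitrary.

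The unit vectors $v_m=p_1^m/\sqrt{m!\,c_1^m}$ satisfy
\begin{equation}\label{eq:v}
p_1v_{m-1}=c_1\theta_mv_m,\qquad p_1^*v_m=c_1\theta_mv_{m-1},\qquad p_j^*v_m=0\quad(j\ge2).
\end{equation}
Hence, for every $m\le n$, each of $\sh P^m$ and $\sh Q^m$ equals $\lambda$ with probability $\ip{\ve_\lambda}{v_m}^2$. We write $\E_m$ and $\Var_m$ for expectation and variance under this law.

\section{An integral equation}\label{s:equation}
Let $K$ also denote convolution with the kernel in \eqref{eq:K}, on $2\pi$-periodic functions. The operator $1+K$ fixes constants and multiplies $\cos jy$ and $\sin jy$ by $1/c_j$. It is bounded below by a positive constant, so its compression to $L^2(-a,a)$ is invertible for $0\le a\le\pi$. For a smooth periodic $f$, define $\res_af$ and $f^\sharp$ by
\[
\res_af(y)+\int_{-a}^aK(y-y')\,\res_af(y')\,dy'=f(y)\quad(y\in\R),\qquad f^\sharp(a)=\res_af(a).
\]
Rescaling the interval to $[-1,1]$ shows that $\res_af(y)$ is smooth in $(a,y)$. Also $\res_a$ preserves parity. Put
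\[
Z=1^\sharp,\qquad C_j=(\cos jy)^\sharp,\qquad S_j=(\sin jy)^\sharp .
\]
Then $Z(0)=Z(\pi)=1$ and $S_j(0)=S_j(\pi)=0$. The next lemma is an instance of Krein's theory \cite{krein55}; we include the short proof.

\begin{lem}\label{l:krein}
The function $Z$ is positive, $Z'(0)=-2K(0)$, and
\begin{equation}\label{eq:ode}
(ZS_j)'=jZC_j,\qquad (C_j/Z)'=-jS_j/Z .
\end{equation}
If $f$ and $g$ are both even or both odd, then
\begin{equation}\label{eq:parseval}
\int_{-a}^ag\,\res_af\,dy=2\int_0^af^\sharp(b)g^\sharp(b)\,db .
\end{equation}
The $S_j$, $j\ge1$, form an orthogonal basis of $L^2(0,\pi)$, with $\int_0^\pi S_j^2=\pi c_j/2$.
\end{lem}
\begin{proof}
Let $r_a^\pm=\res_a[K(\cdot\mp a)]$. Differentiate the defining equation in $a$, and then in $y$ with an integration by parts. This gives
\begin{align*}
\partial_a\res_af&=-\res_af(a)\,r_a^+-\res_af(-a)\,r_a^-,\\
\partial_y\res_af&=\res_a(f')+\res_af(a)\,r_a^+-\res_af(-a)\,r_a^- .
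\end{align*}
Add these at $y=a$ and put $\gamma(a)=2r_a^-(a)$. We get $(f^\sharp)'=(f')^\sharp-\gamma f^\sharp$ for even $f$, and $(f^\sharp)'=(f')^\sharp+\gamma f^\sharp$ for odd $f$. In particular $Z'=-\gamma Z$. This proves the claims about $Z$, and \eqref{eq:ode}.

Since $\res_a$ is symmetric on $L^2(-a,a)$,
\begin{equation}\label{eq:volterra}
\res_ag(\pm a)=g(\pm a)-\int_{-a}^ar_a^\pm g\,dy .
\end{equation}
So the derivative in $a$ of the left side of \eqref{eq:parseval} is
\[
\res_af(a)\res_ag(a)+\res_af(-a)\res_ag(-a)=2f^\sharp(a)g^\sharp(a),
\]
which proves \eqref{eq:parseval}. The case $a=\pi$ gives the orthogonality relations. By \eqref{eq:volterra}, the map $g\mapsto g^\sharp$ on odd functions is the identity plus a Volterra operator on $L^2(0,\pi)$ with bounded kernel. It is therefore invertible, and the $S_j$ are complete.
\end{proof}

Define
\begin{equation}\label{eq:U}
U(a)=\frac{2C_1(a)}{Z(a)},\qquad \Omega(u)=\frac1\pi\int_0^\pi|u-U(a)|\,Z(a)^2\,da .
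\end{equation}
By \eqref{eq:ode}, $U'=-2S_1/Z$. For an even function $\alpha$ write $\hat\alpha(j)=\frac1{2\pi}\int_{-\pi}^\pi\alpha(y)\cos jy\,dy$.

\begin{lem}\label{l:obstacle}
The function $U$ is a decreasing bijection from $[0,\pi]$ to $[-2c_1,2]$. For each $u\in\R$ there is exactly one pair of even functions $\alpha=\alpha_u$, $\beta=\beta_u$ in $L^2(-\pi,\pi)$ with
\begin{equation}\label{eq:obstacle}
\alpha\ge0,\qquad\beta\ge0,\qquad\alpha\beta=0,\qquad(1+K)\alpha-\beta=2\cos y-u .
\end{equation}
We have $u+2\hat\alpha_u(0)=\Omega(u)$. For $f\in C_c^1(\R)$ and $j\ge1$,
\begin{equation}\label{eq:coef}
j\int_\R f'(u)\hat\alpha_u(j)\,du=I_j(f):=\frac2\pi\int_0^\pi f(U(a))S_1(a)S_j(a)\,da .
\end{equation}
\end{lem}
\begin{proof}
If $(\alpha,\beta)$ and $(\tilde\alpha,\tilde\beta)$ are two solutions, then
\[
\ip{\alpha-\tilde\alpha}{(1+K)(\alpha-\tilde\alpha)}=-\ip\alpha{\tilde\beta}-\ip{\tilde\alpha}\beta\le0,
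\]
so they agree. For $u\ge2$ the solution has $\alpha=0$. For $u\le-2c_1$ it has $\alpha=2c_1\cos y-u$.

Now let $u=U(a)$. Put $\alpha=\res_a(2\cos y-u)$ on $[-a,a]$ and $\alpha=0$ elsewhere, and define $\beta$ by the last equation of \eqref{eq:obstacle}. The definition of $U$ gives $\alpha(\pm a)=0$. So $\alpha$ and $\beta$ are Lipschitz, $\beta$ vanishes on $[-a,a]$, and
\begin{equation}\label{eq:odd}
(1+K)(-\alpha')+\beta'=2\sin y .
\end{equation}
We claim that $-\alpha'>0$ on $(0,a)$ and $\beta'>0$ on $(a,\pi)$.

Suppose first that $q\le t$, and identify odd functions with elements of $L^2(0,\pi)$. The operator $-K$ multiplies $\sin jy$ by $(t^j-q^j)/(1-q^j)\in[0,t]$. It also preserves non-negativity. Indeed, for $q=e^{-2L}$ and $t=e^{-2b}$ the multiplier is
\[
e^{-jb}\cdot\frac{\sinh j(L-b)}{\sinh jL}.
\]
The two factors are the multipliers of harmonic extension into a half-strip and into a rectangle, with zero values on the other sides, so the maximum principle applies. The case $q=0$ is a limit of this one. On $(0,a)$, equation \eqref{eq:odd} reads $-\alpha'=2\sin y+(-K)(-\alpha')$, and the Neumann series gives $-\alpha'\ge2\sin y$ there. On $(a,\pi)$ it then gives $\beta'\ge2\sin y$.

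If $t\le q$, note that $(1+K)^{-1}=1+\tilde K$, where $\tilde K$ is $K$ with $q$ and $t$ exchanged. Then \eqref{eq:odd} becomes $(1+\tilde K)\beta'-\alpha'=2c_1\sin y$, and the same argument applies with the roles of $-\alpha'$ and $\beta'$ exchanged. This proves the claim.

Thus $(\alpha,\beta)$ solves \eqref{eq:obstacle}, and $\{\alpha>0\}=(-a,a)$. By uniqueness $U$ is injective. It is continuous, with $U(0)=2$ and $U(\pi)=-2c_1$, so the first assertion follows.

By \eqref{eq:parseval}, for $j\ge0$ and with $C_0=Z$,
\[
\hat\alpha_u(j)=\frac1\pi\int_0^\pi(U(b)-u)_+\,Z(b)C_j(b)\,db .
\]
This also holds for $u\notin[-2c_1,2]$. For $j=0$ it gives the formula for $\Omega$, because $\int_0^\pi Z^2=\pi$ and $\int_0^\pi UZ^2=0$ by \eqref{eq:parseval}. For $j\ge1$, equation \eqref{eq:ode} shows that $\partial_u\hat\alpha_u(j)$ equals $-Z(a)S_j(a)/(\pi j)$ at $u=U(a)$, and vanishes outside $[-2c_1,2]$. Integrating by parts and substituting $u=U(a)$ gives \eqref{eq:coef}.
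\end{proof}

\section{The Gaussian free field for the $q$-weighted algorithm}\label{s:main}
Let $\xi_1,\xi_2,\dots$ be independent stationary centred Gaussian processes on $\R$ with $\E\,\xi_j(s)\xi_j(s')=e^{-j|s-s'|}$. Consider the generalised random field
\begin{equation}\label{eq:field}
H(a,s)=\frac{Z(a)}\pi\sum_{j\ge1}\frac{S_j(a)}{\sqrt{jc_j}}\,\xi_j(s),\qquad(a,s)\in(0,\pi)\times\R .
\end{equation}
By Lemma \ref{l:krein}, the functions $\chi_j=\pi^{-1}\sqrt{2/c_j}\,ZS_j$ form an orthonormal basis of $L^2(\pi Z^{-2}da)$. They vanish at $0$ and $\pi$, and satisfy $-(Z^{-2}\chi_j')'=j^2Z^{-2}\chi_j$. The covariance of $H$ is
\[
\sum_{j\ge1}\chi_j(a)\chi_j(a')\frac{e^{-j|s-s'|}}{2j},
\]
which is therefore the Dirichlet Green function of $-\nabla\cdot(\pi Z^{-2}\nabla)$ on the strip. So $H$ is the GFF with stiffness $\pi/Z(a)^2$.

The area $\int_0^\pi H(a,s)\,|U'(a)|\,da$ equals $\sqrt{c_1}\,\xi_1(s)$. Conditioning it to vanish for all $s$ amounts to deleting the term $j=1$ from \eqref{eq:field}. We call the resulting field $H^\circ$.

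On the discrete side, put $m(s)=\lfloor ne^{-2|s|}\rfloor$ and read the two tableaux as one path of partitions:
\[
\lambda(s)=\sh Q^{m(s)}\quad(s\le0),\qquad\lambda(s)=\sh P^{m(s)}\quad(s\ge0).
\]
For $f\in C_c^1(\R)$ define
\[
H_n(f,s)=\frac1{\theta_{m(s)}}\sum_{x\in\Z}f\Big(\frac x{\theta_{m(s)}}\Big)\big(h_{\lambda(s)}(x)-\E h_{\lambda(s)}(x)\big).
\]
Our main result is part (ii) of the following theorem.

\begin{thm}\label{thm:main}
Fix $q,t\in[0,1)$, let $(P,Q)$ have the law \eqref{eq:law}, and let $n\to\infty$.
\begin{description}
\item[(i)] $\sup_u|\theta_n^{-1}\omega_{\sh P}(u\theta_n)-\Omega(u)|\to0$ in probability.
\item[(ii)] Jointly for any finitely many pairs $(f,s)\in C_c^1(\R)\times\R$, the variables $H_n(f,s)$ converge in law to
\[
\int_0^\pi f(U(a))\,H^\circ(a,s)\,|U'(a)|\,da=\sum_{j\ge2}\frac{I_j(f)}{\sqrt{jc_j}}\,\xi_j(s).
\]
\end{description}
\end{thm}

If $q=t$ then $Z=1$, $U=2\cos a$ and $S_j=\sin ja$, in agreement with Theorem \ref{thm:classical}. If $q\ne t$ then $Z'(0)=-2K(0)\ne0$, so the stiffness is not constant. For example, the $q$-weighted algorithm has $Z(a)=1-\frac q\pi\sin2a+O(q^2)$ for small $q$.

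\section{Locality of the power sums}\label{s:local}
For $z\in\Z+\frac12$, let $\eta_\lambda(z)=1$ if $z=\lambda_i-i+\frac12$ for some $i\ge1$, and $\eta_\lambda(z)=0$ otherwise. We call $\eta_\lambda$ the \emph{code} of $\lambda$. The slope of $\omega_\lambda$ at $z$ is $1-2\eta_\lambda(z)$. The boxes of $\lambda$ correspond to the pairs $z<z'$ with $\eta_\lambda(z)=0$ and $\eta_\lambda(z')=1$, where $z$ specifies the column and $z'$ the row. The arm and leg lengths are the numbers of zeros and of ones strictly between $z$ and $z'$.

Let $A$ be a finite multiset of integers, with multiplicities $A(x)$. We write $\mu\sqcup A$ for the partition with height $h_\mu(x)+A(x)$, if there is one. Its code is
\[
\eta_\mu(z)+A(z-\tfrac12)-A(z+\tfrac12),
\]
and it exists exactly when this expression takes only the values $0$ and $1$. For $F\in\Lambda$ put
\[
F(\mu,A)=\ip{\ve_{\mu\sqcup A}}{F\ve_\mu},
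\]
with the convention that a term involving a non-existent partition is zero. By the Pieri rule these are all the non-zero entries of $F$. We use the same notation for other operators which add boxes. The sum of two multisets is $A\sqcup B$, and the translate by $e\in\Z$ is $A+e$.

Recall that the coproduct $\Delta F=\sum F_{(1)}\otimes F_{(2)}$ is the ring homomorphism with $\Delta p_j=p_j\otimes1+1\otimes p_j$. It satisfies $\Delta g_j=\sum_ig_i\otimes g_{j-i}$.

\begin{lem}\label{l:local}
For each $F\in\Lambda$ there are $C,\delta>0$, depending only on $F,q,t$, such that the following hold for all $\mu,A,B$ and all $d\ge1$.
\begin{description}
\item[(a)] $|F(\mu,A)|\le C$.
\item[(b)] If $\eta_\mu(z)=\eta_{\tilde\mu}(z+e)$ whenever $\dist(z,A)\le d$, then
\[
|F(\mu,A)-F(\tilde\mu,A+e)|\le Ce^{-\delta d}.
\]
\item[(c)] If $\dist(A,B)\ge d$, then
\[
\Big|F(\mu,A\sqcup B)-\sum F_{(1)}(\mu,A)F_{(2)}(\mu,B)\Big|\le Ce^{-\delta d}.
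\]
\item[(d)] If $F=p_j$, then $|F(\mu,A)|\le Ce^{-\delta\diam A}$.
\end{description}
\end{lem}
\begin{proof}
Once (a) is known, it suffices to prove (b) and (c) for large $d$.

First take $F=g_j$ and $|A|=j$. The partition $\lambda=\mu\sqcup A$ exists and differs from $\mu$ by a horizontal strip exactly when $A$ has no repeats and each $x\in A$ satisfies two conditions: $\eta_\mu(x+\frac12)=0$, and either $\eta_\mu(x-\frac12)=1$ or $x-1\in A$. These conditions involve only the sites next to $A$, and they split over parts of $A$ at distance at least $2$.

Suppose they hold. The columns meeting the strip are the zeros at $A+\frac12$ in $\eta_\mu$, and the zeros at $A-\frac12$ in $\eta_\lambda$. Index the boxes of $\lambda$ and of $\mu$ by pairs of sites and take the logarithm of \eqref{eq:pieri}. This gives
\[
\log g_j(\mu,A)=\sum_{z<z'}T(z,z').
\]
Here $T(z,z')$ is a translation invariant function of the restrictions of $\eta_\mu$ and $A$ to $[z-\frac12,z'+\frac12]$. It vanishes if $A$ misses this interval. Since $z'-z$ is the hook length, $|T(z,z')|\le C\max(q,t)^{z'-z}$.

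For each value of $z'-z$ there are $O(z'-z)$ non-zero terms. So the sum is bounded, which is (a), and the terms with $z'-z>d-2$ contribute $O(e^{-\delta d})$. In (b), the remaining terms are the same for $(\mu,A)$ and $(\tilde\mu,A+e)$. In (c), each remaining term involves at most one of $A$ and $B$. Hence $g_j(\mu,A\sqcup B)=g_{|A|}(\mu,A)g_{|B|}(\mu,B)+O(e^{-\delta d})$ when $|A|+|B|=j$, as required.

Next, we have
\[
(FG)(\mu,A)=\sum_{A=A'\sqcup A''}G(\mu,A')\,F(\mu\sqcup A',A''),
\]
with a bounded number of terms. So (a) and (b) pass to products, and they hold on all of $\Lambda$. Suppose (c) holds for $F$ and $G$. Up to $O(e^{-\delta d})$, the entry $(FG)(\mu,A\sqcup B)$ is then the sum of
\[
G_{(1)}(\mu,A')\,G_{(2)}(\mu,B')\,F_{(1)}(\mu\sqcup A'\sqcup B',A'')\,F_{(2)}(\mu\sqcup A'\sqcup B',B'')
\]
over $A=A'\sqcup A''$ and $B=B'\sqcup B''$. The partition $\mu\sqcup A'\sqcup B'$ exists exactly when $\mu\sqcup A'$ and $\mu\sqcup B'$ do. By (b) we may delete $B'$ from the third factor and $A'$ from the fourth, with an exponentially small error. The result is (c) for $FG$.

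Finally, a multiset of size $j$ and positive diameter splits into two non-empty parts at distance at least $(\diam A)/j$. For $F=p_j$ the sum in (c) is then zero, which gives (d).
\end{proof}

For fixed $A$ the map $\mu\mapsto\mu\sqcup A$ is injective. So an operator $X$ which adds boxes satisfies
\begin{equation}\label{eq:norm}
\|X\|\le\sum_A\sup_\mu|X(\mu,A)| .
\end{equation}
We say that $X$ is \emph{localised at} $x$ if it adds a fixed number of boxes and $|X(\mu,A)|\le Ce^{-\delta\diam(A\sqcup\{x\})}$, with $C,\delta>0$ independent of $x$. By \eqref{eq:norm}, its norm is then bounded uniformly in $x$.

We now cut diagrams at a content $x\in\Z$. Let $k=k(\lambda)$ be the number of ones of $\eta_\lambda$ to the right of $x$, and $\ell=\ell(\lambda)$ the number of zeros to the left of $x$. Then
\[
\ell-k=x,\qquad k+\ell=\omega_\lambda(x).
\]
The diagram consists of a rectangle with $k$ rows and $\ell$ columns, a partition $\kappa=(\lambda_1-\ell,\dots,\lambda_k-\ell)$ to its right, and a partition $\nu=(\lambda_{k+1},\lambda_{k+2},\dots)$ below it. Given $k$, the only constraints are that $\kappa$ has at most $k$ rows and $\nu$ has at most $\ell$ columns.

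Let $p_j^+$ act as $p_j$ on $\kappa$, and let $p_j^-$ act as $p_j$ on $\nu$, discarding the terms which violate these constraints. Explicitly,
\[
p_j^+(\lambda,A)=\mathbb I_{A\subset(x,\infty)}\,p_j(\kappa,A-\ell),\qquad
p_j^-(\lambda,A)=\mathbb I_{A\subset(-\infty,x)}\,p_j(\nu,A+k).
\]
Removing boxes preserves the constraints, so the adjoints act exactly as $p_j^*$ on $\kappa$ and on $\nu$. Therefore \eqref{eq:degree} gives the sum rule
\begin{equation}\label{eq:sumrule}
|\lambda|=k\ell+\sum_{j\ge1}c_j^{-1}\big(p_j^+(p_j^+)^*+p_j^-(p_j^-)^*\big).
\end{equation}
Let $M_x(\lambda)$ be the number of boxes of $\lambda$ with content greater than $x$.

\begin{lem}\label{l:cut}
For fixed $i,j\ge1$, the operators
\[
p_j-p_j^+-p_j^-,\qquad[M_x,p_j]-jp_j^+,\qquad[[M_x,p_j],p_i]
\]
are bounded uniformly in $x$.
\end{lem}
\begin{proof}
We show that each is localised at $x$. We have $\eta_\lambda(z)=\eta_\kappa(z-\ell)$ for $z>x$. So if $A\subset(x,\infty)$, the difference $p_j(\lambda,A)-p_j^+(\lambda,A)$ is exponentially small in $\dist(x,A)$ by Lemma \ref{l:local}(b). It is also exponentially small in $\diam A$ by (d). The same holds for $p_j^-$ if $A\subset(-\infty,x)$. For all other $A$ we have $\diam(A\sqcup\{x\})=\diam A$, and (d) suffices. This deals with the first operator. It also deals with the second, because
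\[
[M_x,p_j](\lambda,A)=|A\cap(x,\infty)|\;p_j(\lambda,A).
\]

The entry of the third operator at $(\lambda,A)$ is
\[
\sum_{\substack{A=B\sqcup B'\\|B|=j}}|B\cap(x,\infty)|\,\Big\{p_j(\lambda\sqcup B',B)\,p_i(\lambda,B')-p_i(\lambda\sqcup B,B')\,p_j(\lambda,B)\Big\}.
\]
One of $\diam B$, $\diam B'$ and $\dist(B,B')$ is at least $\frac13\diam A$. So each expression in braces is exponentially small in $\diam A$, by (d) in the first two cases and by (b) in the third. Moreover the expressions in braces sum to zero, since $[p_j,p_i]=0$. If $A$ lies on one side of $x$, then $|B\cap(x,\infty)|$ does not depend on $B$, and the entry vanishes. Otherwise $\diam(A\sqcup\{x\})=\diam A$.
\end{proof}

\begin{lem}\label{l:positive}
Let $w(y)=w_0+2\sum_{j\ge1}w_j\cos jy$ be a non-negative trigonometric polynomial. There is a constant $C$, independent of $x$, such that as quadratic forms on $\Lambda$,
\[
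w_0k+\sum_jw_j\big(p_j^++(p_j^+)^*\big)\ge-C,\qquad
w_0\ell-\sum_j\frac{w_j}{c_j}\big(p_j^-+(p_j^-)^*\big)\ge-C .
\]
\end{lem}
\begin{proof}
The first operator preserves $k$ and $\nu$, so we fix both. The polynomials $\ve_\kappa(z_1,\dots,z_k)$, for $\kappa$ with at most $k$ rows, are orthogonal for a probability measure on the torus $|z_1|=\dots=|z_k|=1$. Their squared norms are
\[
N_\kappa^2=\prod_{(r,r')\in\kappa}\frac{1-q^{r'-1}t^{k-r+1}}{1-q^{r'}t^{k-r}},
\]
where $r$ is the row and $r'$ the column \cite[VI (9.5) and \S9, Example 1]{mac}. The other $\ve_\kappa$ vanish in $k$ variables.

Let $\tilde p_j$ be the matrix of multiplication by $z_1^j+\dots+z_k^j$ in the orthonormal system $\ve_\kappa/N_\kappa$. Then $w_0k+\sum_jw_j(\tilde p_j+\tilde p_j^*)$ is a compression of multiplication by $\sum_rw(\arg z_r)$, so it is non-negative. The entry of $\tilde p_j$ from $\kappa$ to $\tilde\kappa$ is that of $p_j^+$ multiplied by $N_{\tilde\kappa}/N_\kappa$. The box $(r,r')$ has content $x+d$ in $\lambda$, where $d=r'+k-r\ge1$, and its factor in the norm is $1+O(\max(q,t)^d)$. Together with Lemma \ref{l:local}(d), this shows that $\tilde p_j-p_j^+$ is localised at $x$. The first inequality follows.

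By Macdonald duality \cite[VI (5.1)]{mac}, the substitution $p_j\mapsto(-1)^{j-1}c_jp_j$ sends $\ve_\nu$ with parameters $(q,t)$ to $\ve_{\nu'}$ with parameters $(t,q)$. So $-p_j^-/c_j$ is $(-1)^j$ times the operator $p_j^+$ for the transposed diagram and the exchanged parameters. The second inequality is thus the first one for $w(y+\pi)$.
\end{proof}

\section{The limit shape}\label{s:shape}
The next proposition gives both the limit shape and the coefficients of the limiting field.

\begin{prop}\label{p:mean}
Let $m\to\infty$ and $x/\theta_m\to u\in\R$. Then $\E_m|\theta_m^{-1}\omega_\lambda(x)-\Omega(u)|^2\to0$, and for each $j\ge1$,
\begin{equation}\label{eq:mean}
\theta_m^{-1}\ip{v_m}{[M_x,p_j]v_{m-j}}\to j\hat\alpha_u(j).
\end{equation}
For each $j$, the left side of \eqref{eq:mean} is bounded uniformly in $m\ge j$ and $x$.
\end{prop}
\begin{proof}
Write $\theta=\theta_m$. Define $A_0=\E_mk/\theta$, $B_0=\E_m\ell/\theta$ and, for $1\le j\le m$,
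\[
A_j=\frac{\ip{v_m}{p_j^+v_{m-j}}}\theta,\qquad B_j=-\frac{\ip{v_m}{p_j^-v_{m-j}}}{c_j\theta}.
\]
By \eqref{eq:v} and Lemma \ref{l:cut},
\begin{equation}\label{eq:linear}
A_0-B_0=-x/\theta,\qquad A_j/c_j-B_j=\mathbb I_{j=1}+O(1/\theta).
\end{equation}
Evaluate \eqref{eq:sumrule} in the vector $v_m$. We have $\|(p_j^+)^*v_m\|\ge\theta|A_j|$ and $\|(p_j^-)^*v_m\|\ge c_j\theta|B_j|$. Since $\ell-k$ is constant, $\E_m(k\ell)=\theta^2A_0B_0+\Var_mk$. Hence
\begin{equation}\label{eq:energy}
c_1\ge\frac{\Var_mk}{\theta^2}+A_0B_0+\sum_{j\ge1}\big(A_j^2/c_j+c_jB_j^2\big).
\end{equation}
By Lemma \ref{l:cut}, the left side of \eqref{eq:mean} is $jA_j+O(1/\theta)$, so it is bounded as claimed.

Pass to a subsequence along which all $A_j$ and $B_j$ converge, and $\theta^{-2}\Var_mk$ converges to some $V\ge0$. By \eqref{eq:energy} and Fatou's lemma, the limits of $A_j$ and $B_j$ are the Fourier coefficients $\hat\alpha(j)$ and $\hat\beta(j)$ of two even $L^2$ functions. By \eqref{eq:linear}, these satisfy the last equation of \eqref{eq:obstacle}. We check the other three conditions.

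First, the limits do not change if $m$ is replaced by $m-1$. For $j=0$ this holds because adding a box changes $k$ by at most $1$. For $j\ge1$ put $W=[M_x,p_j]$. Since $[W,p_1]$ is bounded, \eqref{eq:v} gives
\[
\theta_{m-j}\ip{v_m}{Wv_{m-j}}=\theta_m\ip{v_{m-1}}{Wv_{m-1-j}}+O(1).
\]
This proves the assertion for $A_j$, and \eqref{eq:linear} gives it for $B_j$.

Now evaluate the first inequality of Lemma \ref{l:positive} in the vector $v_m+\dots+v_{m-N+1}$, where $N$ is fixed and exceeds the degree of $w$. Dividing by $N\theta$ and taking the limit gives
\[
w_0\hat\alpha(0)+2\sum_j(1-j/N)\,w_j\hat\alpha(j)\ge0 .
\]
Letting $N\to\infty$ gives $\int w\alpha\ge0$. Taking for $w$ symmetrised translates of the Fej\'er kernels shows that $\alpha\ge0$. The second inequality gives $\beta\ge0$ in the same way.

Finally, \eqref{eq:linear} implies $c_1=\sum_{j\ge1}c_j\big(\hat\alpha(j)/c_j-\hat\beta(j)\big)^2$. Subtracting this from the limit of \eqref{eq:energy}, we obtain
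\[
0\ge V+\hat\alpha(0)\hat\beta(0)+2\sum_{j\ge1}\hat\alpha(j)\hat\beta(j)=V+\frac1{2\pi}\int_{-\pi}^\pi\alpha\beta\,dy .
\]
So $V=0$ and $\alpha\beta=0$. By Lemma \ref{l:obstacle}, $\alpha=\alpha_u$ for every choice of subsequence. Since $\omega_\lambda(x)=x+2k$, both limits follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Proposition \ref{p:mean} gives convergence at each $u$. Profiles are $1$-Lipschitz, so the convergence is uniform on $[-2c_1,2]$. At the ends of this interval and outside it, $\Omega(u)=|u|$. Since $h_\lambda(x)$ decreases as $x$ moves away from $0$, the convergence is uniform on $\R$.
\end{proof}

\section{The fluctuations}\label{s:gauss}
Let $\mathcal F$ be the Hilbert space completion of $\R[p_2,p_3,\dots]\subset\Lambda$. It has the orthogonal basis $p_\rho$, where $\rho$ runs over partitions with no part equal to $1$. Let $D$ be the degree operator, $Dp_\rho=|\rho|p_\rho$.

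The map $p_\rho v_{m-|\rho|}\mapsto p_\rho$ identifies $\Lambda^m$ isometrically with the subspace $\{D\le m\}$ of $\mathcal F$. We regard an operator from $\Lambda^m$ to $\Lambda^{m'}$ as an operator on $\mathcal F$ which vanishes on $\{D>m\}$. Under this identification, $p_j$ and $p_j^*$ keep their meaning for $j\ge2$. On $\Lambda^m$ we have
\begin{equation}\label{eq:D}
p_1^*=\sqrt{c_1(m-D)},\qquad D=m-c_1^{-1}p_1p_1^* .
\end{equation}

We also use the standard identification of $\mathcal F$ with the $L^2$ space of independent standard Gaussians $\xi_2,\xi_3,\dots$, which sends monomials to products of Hermite polynomials. It turns $(p_j+p_j^*)/\sqrt{jc_j}$ into multiplication by $\xi_j$. It turns $e^{-sD}$ into the transition semigroup of the process $(\xi_j(s))_{j\ge2}$ of Section \ref{s:main}.

Fix $f\in C_c^1(\R)$ and put
\[
\Xi=\sum_{j\ge2}\frac{I_j(f)}{jc_j}(p_j+p_j^*).
\]
By Lemma \ref{l:krein}, $\sum_jI_j(f)^2/c_j<\infty$. So $\Xi$ is multiplication by a Gaussian variable, and the polynomials are a core for it.

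Given $m$, write $\theta=\theta_m$ and define a diagonal operator on all of $\Lambda$ by
\[
Y=\frac1\theta\sum_xf\Big(\frac x\theta\Big)\big(h_\lambda(x)-\E_mh_\lambda(x)\big).
\]
Summation by parts gives
\begin{equation}\label{eq:Y}
Y=\frac1\theta\sum_x\Big(f\Big(\frac{x+1}\theta\Big)-f\Big(\frac x\theta\Big)\Big)M_x+\text{constant}.
\end{equation}
For any operator $X$ and fixed $d\ge0$, let $X^{(d)}$ be its restriction to $\Lambda^{m-d}$, regarded as an operator on $\mathcal F$.

\begin{prop}\label{p:operator}
As $m\to\infty$, we have $Y^{(0)}p_\tau\to\Xi p_\tau$ in norm for every basis vector $p_\tau$ of $\mathcal F$. Consequently $e^{iY^{(0)}}\to e^{i\Xi}$ strongly on the complexification of $\mathcal F$.
\end{prop}
\begin{proof}
\emph{Step 1: the first commutators become scalars.} Fix $j\ge2$ and let $X=[p_j^*,Y]$. Its adjoint $[Y,p_j]$ has entries $\theta^{-1}\sum_{x\in A}f(x/\theta)\,p_j(\mu,A)$. So \eqref{eq:norm} and Lemma \ref{l:local}(d) give $\|X\|=O(1)$. By \eqref{eq:Y} and Lemma \ref{l:cut},
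\begin{equation}\label{eq:double}
\|[p_r^*,X]\|=O(1/\theta)\qquad\text{for each }r\ge1 .
\end{equation}
By \eqref{eq:Y}, Proposition \ref{p:mean}, dominated convergence and \eqref{eq:coef},
\begin{equation}\label{eq:vacuum}
\ip1{X^{(0)}1}=\ip{v_m}{[Y,p_j]v_{m-j}}\to I_j(f).
\end{equation}

Pass to a subsequence along which every $X^{(d)}$ converges weakly. Take $r=1$ in \eqref{eq:double}, divide by $\theta$ and use \eqref{eq:D}. This shows that the limit $X_\infty$ does not depend on $d$. For $r\ge2$, \eqref{eq:double} then gives
\[
\ip{p_rp_\rho}{X_\infty p_\tau}=\ip{p_\rho}{X_\infty p_r^*p_\tau}.
\]
Hence $X_\infty^*$ acts on polynomials as multiplication by the series $G=X_\infty^*1=\sum_\rho G_\rho p_\rho$. If $n_r(\rho)$ is the number of parts of $\rho$ equal to $r$, then
\[
\frac{\|Gp_r^N\|^2}{\|p_r^N\|^2}=\sum_\rho G_\rho^2\,\|p_\rho\|^2\binom{N+n_r(\rho)}N .
\]
The left side is bounded in $N$, because $X_\infty$ is bounded. So $G_\rho=0$ whenever $n_r(\rho)>0$. As $r\ge2$ is arbitrary, $G$ is a constant, which is $I_j(f)$ by \eqref{eq:vacuum}. Thus $X^{(d)}\to I_j(f)$ weakly along the full sequence, for every $d$.

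\emph{Step 2: the entries converge.} By Step 1,
\[
\ip{p_jp_\rho}{Y^{(d)}p_\tau}=\ip{p_\rho}{Y^{(d+j)}p_j^*p_\tau}+I_j(f)\ip{p_\rho}{p_\tau}+o(1).
\]
The entries of $\Xi$ satisfy the same recursion exactly, since $[p_j^*,\Xi]=I_j(f)$. Adding a box changes $Y$ by $O(1/\theta)$, so $\ip1{Y^{(d)}1}=\E_{m-d}Y\to0=\ip1{\Xi1}$. Both operators are symmetric. Induction on $|\rho|+|\tau|$ therefore gives $\ip{p_\rho}{Y^{(d)}p_\tau}\to\ip{p_\rho}{\Xi p_\tau}$ for all $\rho,\tau,d$.

\emph{Step 3: no mass escapes to high degrees.} We work on $\Lambda^m$. In the basis $\ve_\lambda$, the matrix $c_1^{-1}p_1p_1^*$ has non-negative entries, and its norm is $m$. It only connects partitions which differ by moving at most one box. On such a pair the values of $Y$ differ by at most $2\|f\|_\infty/\theta$. Comparing entries and using \eqref{eq:D}, we get
\[
\|[Y,[Y,D]]\|\le4\|f\|_\infty^2\,m/\theta^2=4c_1\|f\|_\infty^2 .
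\]
Let $\phi=Y^{(0)}p_\tau$. The identity $2YDY=Y^2D+DY^2-[Y,[Y,D]]$ gives
\[
\ip\phi{D\phi}\le|\tau|\,\|\phi\|^2+O(1)\le|\tau|\,\|\mathbb I_{D\le2|\tau|}\,\phi\|^2+\tfrac12\ip\phi{D\phi}+O(1).
\]
Each subspace $\{D\le N\}$ is finite dimensional. So the first term on the right is bounded by Step 2, and hence $\ip\phi{D\phi}=O(1)$. It follows that $\|\mathbb I_{D>N}\phi\|^2=O(1/N)$ uniformly in $m$. Together with Step 2 this proves convergence in norm.

Convergence of self-adjoint operators on a common core implies strong convergence of the unitary groups \cite[Theorems VIII.25 and VIII.21]{rs80}. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By linearity in $f$, it is enough to find the limit of $\E\exp\big(i\sum_rH_n(f_r,s_r)\big)$ for $s_1<\dots<s_N$. We may assume that one of the $s_r$ is $0$.

For $m\le m'$, let $T:\Lambda^m\to\Lambda^{m'}$ be the multiple of $p_1^{m'-m}$ which sends $v_m$ to $v_{m'}$. As an operator on $\mathcal F$ it is diagonal:
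\[
Tp_\rho=\Big(\frac{m(m-1)\cdots(m-|\rho|+1)}{m'(m'-1)\cdots(m'-|\rho|+1)}\Big)^{1/2}p_\rho\qquad(|\rho|\le m).
\]
Let $T_r$ be this operator when $m$ and $m'$ are the smaller and the larger of $m(s_r)$ and $m(s_{r+1})$. It is a symmetric contraction. Since $s_r$ and $s_{r+1}$ do not have opposite signs, $T_r\to e^{-(s_{r+1}-s_r)D}$ strongly.

Let $Y_r$ and $\Xi_r$ be the operators $Y^{(0)}$ and $\Xi$ for $f=f_r$ and $m=m(s_r)$. In \eqref{eq:law}, summing over the shapes of $Q$ between two observation times produces a power of $p_1$. The corresponding sum for $P$ produces its adjoint. The normalising factors of the operators $T$ and of the two end vectors $v_m$ multiply to $1/(n!\,c_1^n)$. Hence
\[
\E\exp\Big(i\sum_rH_n(f_r,s_r)\Big)=\ip1{e^{iY_N}T_{N-1}\cdots e^{iY_2}T_1e^{iY_1}1}.
\]
By Proposition \ref{p:operator}, all the factors are strongly convergent contractions. The limit is therefore
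\[
\ip1{e^{i\Xi_N}e^{-(s_N-s_{N-1})D}\cdots e^{-(s_2-s_1)D}e^{i\Xi_1}1}
=\E\exp\Big(i\sum_r\sum_{j\ge2}\frac{I_j(f_r)}{\sqrt{jc_j}}\,\xi_j(s_r)\Big),
\]
where the equality is the Markov property of $(\xi_j(s))_{j\ge2}$.
\end{proof}

\section{Other insertion algorithms}\label{s:other}
The algorithm entered the proof only through the law \eqref{eq:law}. Aigner and Frieden \cite[Section 4.6]{af22} construct a growth rule whose output on a uniform permutation has this law, for every $q,t\in[0,1)$. Together with its column version, it specialises to the algorithm of Section \ref{s:qrs}, to the $q$-weighted row insertion of Borodin and Petrov \cite{bp16}, and to the Hall-Littlewood insertion of Bufetov and Petrov \cite{bup15}. So Theorem \ref{thm:main} applies to all of these. The kernel in \eqref{eq:K} is
\[
K(y)=\frac1\pi\sum_{j\ge1}\frac{q^j\cos jy}{1-q^j}
\]
for the two $q$-weighted algorithms, and
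\[
K(y)=\frac1{2\pi}\Big(1-\frac{1-t^2}{1-2t\cos y+t^2}\Big)
\]
for the Hall-Littlewood one.

Permutation input is essential to our argument. Because \eqref{eq:law} is symmetric in $P$ and $Q$, the law of the shape is given by the squared coordinates of a single unit vector. This is what lets operator norms control expectations. For random words over a finite alphabet the two tableaux carry different weights, and our proof does not cover that case.

\begin{thebibliography}{99}
\bibitem{ach24} A. Aggarwal, I. Corwin and M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.
\bibitem{ahn20} A. Ahn. Global universality of Macdonald plane partitions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56, 2020.
\bibitem{af22} F. Aigner and G. Frieden. $q$RS$t$: a probabilistic Robinson-Schensted correspondence for Macdonald polynomials. \emph{Int. Math. Res. Not.} 2022, 13505--13568.
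\bibitem{br87} A. Berele and A. Regev. Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras. \emph{Adv. Math.} 64, 1987.
\bibitem{borodin18} A. Borodin. Stochastic higher spin six vertex model and Macdonald measures. \emph{J. Math. Phys.} 59, 2018.
\bibitem{bc14} A. Borodin and I. Corwin. Macdonald processes. \emph{Probab. Theory Related Fields} 158, 2014.
\bibitem{bcf18} A. Borodin, I. Corwin and P. L. Ferrari. Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes. \emph{Probab. Theory Related Fields} 172, 2018.
\bibitem{bg15} A. Borodin and V. Gorin. General $\beta$-Jacobi corners process and the Gaussian free field. \emph{Comm. Pure Appl. Math.} 68, 2015.
\bibitem{bp16} A. Borodin and L. Petrov. Nearest neighbor Markov dynamics on Macdonald processes. \emph{Adv. Math.} 300, 2016.
\bibitem{bd18} Y. Brun and J. Dubail. The inhomogeneous Gaussian free field, with application to ground state correlations of trapped 1d Bose gases. \emph{SciPost Phys.} 4, 2018.
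\bibitem{bup15} A. Bufetov and L. Petrov. Law of large numbers for infinite random matrices over a finite field. \emph{Selecta Math.} 21, 2015.
\bibitem{dimitrov18} E. Dimitrov. KPZ and Airy limits of Hall-Littlewood random plane partitions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54, 2018.
\bibitem{df16} M. Do{\l}\c ega and V. F\'eray. Gaussian fluctuations of Young diagrams and structure constants of Jack characters. \emph{Duke Math. J.} 165, 2016.
\bibitem{dklm26} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. Preprint, 2026.
\bibitem{fulman05} J. Fulman. Stein's method and Plancherel measure of the symmetric group. \emph{Trans. Amer. Math. Soc.} 357, 2005.
\bibitem{gmt17} A. Giuliani, V. Mastropietro and F. L. Toninelli. Height fluctuations in interacting dimers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53, 2017.
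\bibitem{gorin26} V. Gorin. A law of large numbers for Macdonald coherent measures. arXiv:2609.14217.
\bibitem{gbdj19} E. Granet, L. Budzynski, J. Dubail and J. L. Jacobsen. Inhomogeneous Gaussian free field inside the interacting arctic curve. \emph{J. Stat. Mech.}, 2019.
\bibitem{io02} V. Ivanov and G. Olshanski. Kerov's central limit theorem for the Plancherel measure on Young diagrams. In \emph{Symmetric Functions 2001}, Kluwer, 2002.
\bibitem{kerov93} S. Kerov. Gaussian limit for the Plancherel measure of the symmetric group. \emph{C. R. Acad. Sci. Paris} 316, 1993.
\bibitem{kbi93} V. E. Korepin, N. M. Bogoliubov and A. G. Izergin. \emph{Quantum Inverse Scattering Method and Correlation Functions}. Cambridge University Press, 1993.
\bibitem{krein55} M. G. Krein. Continuous analogues of propositions on polynomials orthogonal on the unit circle. \emph{Dokl. Akad. Nauk SSSR} 105, 1955.
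\bibitem{ls77} B. F. Logan and L. A. Shepp. A variational problem for random Young tableaux. \emph{Adv. Math.} 26, 1977.
\bibitem{mac} I. G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Second edition, Oxford University Press, 1995.
\bibitem{moll23} A. Moll. Gaussian asymptotics of Jack measures on partitions from weighted enumeration of ribbon paths. \emph{Int. Math. Res. Not.}, 2023.
\bibitem{op13} N. O'Connell and Y. Pei. A $q$-weighted version of the Robinson-Schensted algorithm. \emph{Electron. J. Probab.} 18, 2013.
\bibitem{pei14} Y. Pei. A symmetry property for $q$-weighted Robinson-Schensted and other branching insertion algorithms. \emph{J. Algebraic Combin.} 40, 2014.
\bibitem{raposo} G. Raposo. Global fluctuations for standard Young tableaux. Preprint, 2025.
\bibitem{rs80} M. Reed and B. Simon. \emph{Methods of Modern Mathematical Physics I: Functional Analysis}. Academic Press, 1980.
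\bibitem{vk77} A. M. Vershik and S. V. Kerov. Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux. \emph{Soviet Math. Dokl.} 18, 1977.
\end{thebibliography}
\end{document}
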